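\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{theoremA}{Theorem A}
\numberwithin{equation}{section}

\newcommand{\s}{\sigma}
\newcommand{\g}{\gamma}
\newcommand{\z}{\zeta}
\newcommand{\e}{\varepsilon}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}

\title[Simple zeros of $\zeta^{(k)}(s)$]
{Simple zeros of the derivatives\\ of the Riemann zeta-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove unconditionally that, for every $k\ge1$, a positive proportion of
the zeros of $\z^{(k)}(s)$ are simple and at least $5/12$ of them are
distinct. We also prove that the upper density of the simple zeros tends to
$1$ as $k\to\infty$. Our main estimate treats all the derivatives at once:
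for every fixed $K$, the number of coincidences among the zeros of
$\z,\z',\dots,\z^{(K)}$ up to height $T$ is at most $7/12+o(1)$ times the
number of zeros of $\z$ alone.
\end{abstract}

\maketitle

\section{Introduction}

Write $s=\s+it$, and let $\z^{(k)}(s)$ be the $k$th derivative of the Riemann
zeta-function. Let $N_k(T)$ count its zeros with $0<t\le T$ according to
multiplicity. Let $N_k^d(T)$ count the distinct ones and $N_k^*(T)$ the simple
ones. We omit the subscript when $k=0$, and we put $L=\log T$. Berndt~\cite{Be}
proved that for each $k\ge1$
\begin{equation}\label{berndt}
N_k(T)=\frac{T}{2\pi}\log\frac{T}{4\pi}-\frac{T}{2\pi}+O(\log T),
\end{equation}
so that $N_k(T)\sim N(T)\sim TL/2\pi$. Spira~\cite{S1,S2} showed that the
non-real zeros of $\z^{(k)}$ lie in a vertical strip. He also showed that,
with finitely many exceptions, its real zeros consist of one zero in each
interval $(-2n-1,-2n+1)$, $n\ge1$.

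Much is known about the location of these zeros. Speiser~\cite{Sp} related the
zeros of $\z'$ to the Riemann hypothesis, and Levinson and
Montgomery~\cite{LM} proved that almost all zeros of $\z^{(k)}$ lie
arbitrarily close to the critical line. Far less is known about their
multiplicities, although one expects every non-real zero to be simple.

For $\z$ itself, Heath-Brown~\cite{HB} and Selberg observed that Levinson's
method gives a positive proportion of simple zeros. It is now known that more
than two thirds of the zeros are simple, and that
\begin{equation}\label{fivesixths}
N^d(T)\ge\big(\tfrac56-o(1)\big)N(T);
\end{equation}
see Alp\"oge and Furman~\cite{AF} and Lamzouri~\cite[Theorem 1.1]{La}. For the
derivatives of the completed function $\xi(s)$, Conrey~\cite{Co} showed that
the proportion of simple zeros tends to $1$ with the order of the derivative.
These results use the symmetry of the zeros about the critical line, which the
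zeros of $\z^{(k)}$ do not have when $k\ge1$. For large $k$, Binder, Pauli and
Saidak~\cite{BPS} found strips far to the right in which all zeros of
$\z^{(k)}$ are simple, and for every $k$ Voronin's universality theorem gives
$N_k^*(T)\gg T$. Both results concern a set of zeros of density zero. As far
as we know, it has remained open for every $k\ge1$ whether a positive
proportion of the zeros of $\z^{(k)}$ are simple.

In this article we answer this question affirmatively for all $k$. We also
prove an analogue of Conrey's theorem, namely
\begin{equation}\label{limsup}
\lim_{k\to\infty}\ \limsup_{T\to\infty}\frac{N_k^*(T)}{N_k(T)}=1 .
\end{equation}

\section{Main results}

For an integer $K\ge1$, let $\nu_K(s)$ be the number of $k\in\{0,\dots,K\}$
for which $\z^{(k)}(s)=0$. With $a^+=\max(a,0)$, put
\[
E_K(T)=\sum_{s\,:\ 0<t\le T}(\nu_K(s)-1)^+ .
\]
This sum counts the coincidences among the zeros of $\z,\dots,\z^{(K)}$. A
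multiple zero of $\z^{(k)}$ is a common zero of $\z^{(k)}$ and $\z^{(k+1)}$.
Hence $E_K(T)$ is at least the sum, over $0\le k<K$, of the number of distinct
multiple zeros of $\z^{(k)}$. The bound for $E_K(T)$ supplied by
\eqref{berndt} grows linearly with $K$. Our main estimate removes this growth.

\begin{theorem}\label{thm main}
For every fixed $K\ge1$ we have, as $T\to\infty$,
\[
E_K(T)\le N(T)-\tfrac12N^d(T)+o(N(T)).
\]
In particular, $E_K(T)\le(\frac7{12}+o(1))N(T)$.
\end{theorem}

For a single derivative, Theorem~\ref{thm main} does not exclude the
possibility that all zeros are double. We exclude it by studying $\z'/\z$ just
to the right of the critical line.

\begin{theorem}\label{thm positive}
For every $k\ge1$ there is a constant $c_k>0$ such that
$N_k^*(T)\ge c_kN_k(T)$ for all sufficiently large $T$.
\end{theorem}

The same study shows that zeros of very high multiplicity are rare (see
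Section~\ref{sec last}). Together with Theorem~\ref{thm main}, this gives the
next two results.

\begin{theorem}\label{thm explicit}
For every fixed $k\ge1$, each of the quantities
\[
N_k^d(T)\qquad\text{and}\qquad
\tfrac13\big(N_k^*(T)+N_{k+1}^*(T)+N_{k+2}^*(T)\big)
\]
is at least $\frac12N^d(T)-o(N(T))$, and hence at least
$(\frac5{12}-o(1))N_k(T)$.
\end{theorem}

\begin{theorem}\label{thm limit}
Every sequence of values of $T$ tending to infinity has a subsequence along
which all the limits
\[
\kappa_k=\lim\frac{N_k^*(T)}{N_k(T)}\qquad(k\ge1)
\]
exist, and $\kappa_k\to1$ as $k\to\infty$. In particular \eqref{limsup} holds.
Moreover, for every $\e>0$ there is a $K$ such that, for all sufficiently
large $T$,
\[
\max_{1\le k\le K}\frac{N_k^*(T)}{N_k(T)}>1-\e .
\]
\end{theorem}

The bound \eqref{fivesixths} is used only to obtain the numbers $7/12$ and
$5/12$. We do not compute $c_k$, and we do not prove \eqref{limsup} with
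$\liminf$ in place of $\limsup$.

\section{The Proof of Theorem \ref{thm main}}

\subsection{The approach to the proof of Theorem \ref{thm main}}

We construct a function $F$ which is a homogeneous polynomial of large degree
$D$ in $\z$ and its derivatives. Littlewood's lemma shows that $F$ has at most
about $DN(T)$ zeros up to height $T$. We arrange that $F$ vanishes to order
nearly $(c-1)D$ wherever $c$ independent linear forms in $\z,\dots,\z^{(K)}$,
taken from a given finite list, vanish. The length of the list affects $D$,
but not the ratio of these two quantities. The functional equation then lets
us count most coincidences twice, once at $s$ and once at $1-\bar s$.

The polynomial is found by counting dimensions, in the manner of the jet
differentials of Green and Griffiths~\cite{GG}. As in their work and that of
Demailly~\cite{De}, the gain comes from allowing derivatives of very high
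order. Similar interpolation arguments occur in the list decoding of
Reed--Solomon codes. The weight $c-1$ is the one that Vojta's conjecture
attaches to a subvariety of codimension $c$ (see Silverman~\cite{Si}).

We now fix the notation. The functional equation reads $\z(1-s)=X(s)\z(s)$,
where $X(s)=2(2\pi)^{-s}\Gamma(s)\cos(\pi s/2)$. With $\psi=\Gamma'/\Gamma$,
the function
\[
\omega(s)=\frac{X'}{X}(s)=\psi(s)-\log2\pi-\frac\pi2\tan\frac{\pi s}{2}
\]
is holomorphic for $t>0$. Let $w_0,w_1,\dots$ and $x_0,x_1,\dots$ be
indeterminates. Put $\cR=\CC[w_0,w_1,\dots]$, and let $\FF$ be its field of
fractions. Let $\partial$ be the $\CC$-linear derivation of
$\FF[x]=\FF[x_0,x_1,\dots]$ with $\partial w_j=w_{j+1}$ and
$\partial x_j=x_{j+1}$. For $W\in\cR[x]$, we write $W[s]$ for the result of
the substitution
\[
w_j\mapsto\omega^{(j)}(s),\qquad x_j\mapsto\z^{(j)}(s).
\]
Then $W[s]$ is holomorphic for $t>0$, and its derivative is $(\partial W)[s]$.

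We use two classical facts: neither $\Gamma$ (H\"older~\cite{Ho}) nor $\z$
(see Ostrowski~\cite{Os}) satisfies a non-trivial algebraic differential
equation over $\CC(s)$. We also use the following result on binomial
determinants (see Gessel and Viennot~\cite{GV}).

\begin{theoremA}
Let $0\le j_1<\dots<j_r$ and $0\le k_1<\dots<k_r$ be integers with
$j_i\le k_i$ for every $i$. Then
$\det\big(\binom{k_a}{j_b}\big)_{1\le a,b\le r}>0$.
\end{theoremA}

\subsection{Preliminary Lemmas}

\begin{lemma}\label{lem coeff}
Let $a\in\cR$ be non-zero. Then there are integers $p,\ell\ge0$ and a complex
number $c\ne0$ such that
\[
a[s]=(c+o(1))\,s^{-p}(\log s)^{\ell}
\]
as $t\to+\infty$, uniformly in every fixed vertical strip.
\end{lemma}

\begin{proof}
For $j\ge1$, Stirling's formula gives $\psi^{(j)}(s)$ an asymptotic expansion
$g_j\in\CC[[1/s]]$ in the sector $|\arg s|\le3\pi/4$. We first show that the
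$g_j$ are algebraically independent over $\CC$.

Suppose that $P(g_1,\dots,g_n)=0$ with $P\ne0$. The shift $s\mapsto s+m$ is an
automorphism of the field $\CC((1/s))$. For integers $m\ge1$ the recurrence
for $\psi$ gives
\[
g_j(s+m)=g_j(s)+u_{j,m}(s),\qquad
u_{j,m}(s)=(-1)^jj!\sum_{i=0}^{m-1}(s+i)^{-j-1}.
\]
So the non-zero polynomial $Q(u_1,\dots,u_n)=P(g_1+u_1,\dots,g_n+u_n)$
vanishes at all the points $(u_{1,m},\dots,u_{n,m})\in\CC(s)^n$. Expanding the
coefficients of $Q$ in a basis of their span over $\CC(s)$, we obtain a
non-zero polynomial over $\CC(s)$ which vanishes at the same points. For $s>0$
we have $u_{j,m}(s)\to-\psi^{(j)}(s)$ as $m\to\infty$. Hence
$\psi',\dots,\psi^{(n)}$ are algebraically dependent over $\CC(s)$, contrary
to H\"older's theorem.

For $j\ge1$ we have $\omega^{(j)}(s)-\psi^{(j)}(s)\ll e^{-\pi t}$, so
$\omega^{(j)}$ also has the expansion $g_j$ as $t\to+\infty$ in a strip. Write
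$a=\sum_\ell w_0^\ell P_\ell(w_1,w_2,\dots)$. By what we have shown, each
non-zero $P_\ell$ satisfies $P_\ell[s]\sim c_\ell s^{-p_\ell}$ with
$c_\ell\ne0$. Also $\omega(s)\sim\log s$. Among the terms with the least
$p_\ell$, the one with the largest $\ell$ therefore dominates the whole sum.
\end{proof}

\begin{lemma}\label{lem count}
Let $W\in\cR[x]$ be non-zero and homogeneous of degree $D\ge1$ in the $x_j$,
and let $A_0\ge1$. Then $W[s]$ has at most $(D+o(1))N(T)$ zeros, counted with
multiplicity, in the region $|\s|\le A_0$, $1\le t\le T$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem coeff} we can choose $p$ and $\ell$ so that, after
multiplication by $s^p(\log s)^{-\ell}$, the coefficients of $W[s]$ tend to
constants, not all zero, as $t\to+\infty$ in any strip. Let $W_0\in\CC[x]$
have these constants as its coefficients. For $\s>1$ the function $W_0[s]$ is
an absolutely convergent Dirichlet series. It is not identically zero, because
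$\z$ satisfies no algebraic differential equation. Let $bn^{-s}$ be its first
non-zero term, and put
\[
F(s)=b^{-1}n^s s^p(\log s)^{-\ell}\,W[s].
\]
We may fix $B>A_0+1$ and $T_1>1$ so that $|F(B+it)-1|<1/2$ for $t\ge T_1$.

Fix $A>A_0+1$. The function $F$ has polynomial growth as $t\to+\infty$ in any
strip. Since $\z(s)\ll t^{1/2-\s}$ for bounded $\s\le-1$, Cauchy's estimate
gives $\z^{(j)}(-A+it)\ll t^{A+1}$ for each $j$. Hence
$F(-A+it)\ll t^{D(A+1)}$.

Apply Littlewood's lemma \cite[\S9.9]{T} to the rectangle $-A\le\s\le B$,
$T_1\le t\le T$. The right side contributes $O(T)$. The horizontal sides
contribute $O(L)$, by the usual application of Jensen's formula
\cite[\S9.4]{T}. Thus
\[
2\pi\sum_\varrho(\Re\varrho+A)\le D(A+1)TL+O(T),
\]
where $\varrho$ runs over the zeros of $F$ in the rectangle. The number of
zeros in the statement is therefore at most
\[
\frac{A+1}{A-A_0}\cdot\frac{DTL}{2\pi}+O(T).
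\]
Since $A$ may be arbitrarily large, the lemma follows.
\end{proof}

\subsection{Construction of the auxiliary polynomial}

The \emph{weight} of the monomial $x_{j_1}\cdots x_{j_D}$ is $j_1+\dots+j_D$.
Let $\lambda>0$ and $q=e^{-\lambda}$. For $S\subset\{0,\dots,K\}$, let
$Z_{D,S}$ be the sum of $q^{\text{weight}}$ over the monomials of degree $D$
which contain no $x_k$ with $k\in S$. Monomials of degree $D$ correspond to
partitions into at most $D$ parts, so
\[
Z_D:=Z_{D,\emptyset}=\prod_{i=1}^D(1-q^i)^{-1}.
\]
We shall take $D$ close to $\lambda^{-1}\log(1/\lambda)$. This is the typical
number of parts of a partition at this scale, as found by Erd\H os and
Lehner~\cite{EL}.

\begin{lemma}\label{lem partitions}
Let $\lambda$ be sufficiently small in terms of $K$, and let
$D=\lceil\lambda^{-1}\log(1/\lambda)\rceil$. Then for every
$S\subset\{0,\dots,K\}$ we have
\[
Z_{D,S}\ll_K\lambda^{|S|}Z_D .
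\]
\end{lemma}

\begin{proof}
Put $\theta=q^D$, so that $0<\theta\le\lambda$. For $I\subset S$, the
monomials divisible by $\prod_{k\in I}x_k$ contribute
$Z_{D-|I|}\prod_{k\in I}q^k$ to $Z_D$. By inclusion and exclusion,
\begin{equation}\label{incl}
\frac{Z_{D,S}}{Z_D}=\sum_{I\subset S}(-1)^{|I|}f_I(\theta,\lambda),\qquad
f_I=\prod_{k\in I}e^{-k\lambda}\prod_{0\le i<|I|}(1-\theta e^{i\lambda}).
\end{equation}
Here $i$ is an integer index. Regard $\theta$ and $\lambda$ as independent
variables. The right side of \eqref{incl} is then an entire function depending
only on $S$. It is enough to show that its Taylor coefficients at the origin
of total degree less than $|S|$ vanish.

For $k\in S$, let $\eta_k$ be $1$ if $k\in I$ and $0$ otherwise. Put
$r=\sum_{k\in S}\eta_k=|I|$. Then
\[
\log f_I=-\lambda\sum_{k\in S}k\eta_k
-\sum_{l\ge1}\sum_{a\ge0}\frac{\theta^l}{l}\,\frac{(l\lambda)^a}{a!}
\sum_{0\le i<r}i^a .
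\]
The innermost sum is a polynomial in $r$ of degree $a+1\le a+l$. So the
coefficient of $\theta^l\lambda^a$ in $\log f_I$ is a polynomial in the
$\eta_k$ of degree at most $l+a$. This property is preserved by sums and
products of power series, and hence it holds for $f_I$. The alternating sum
over $I$ annihilates every polynomial in the $\eta_k$ of degree less than
$|S|$, since each of its monomials omits some variable. This proves the lemma.
\end{proof}

If $V$ is an $\FF$-subspace of the span of $x_0,\dots,x_K$, we write $(V)$ for
the ideal that it generates in $\FF[x]$.

\begin{lemma}\label{lem aux}
Let $V_1,\dots,V_n$ be $\FF$-subspaces of the span of $x_0,\dots,x_K$, with
dimensions $d_1,\dots,d_n\ge2$. Let $0<\e<1$. Then there are positive integers
$D$ and $M\ge(1-\e)D$, and a non-zero $W\in\cR[x]$ homogeneous of degree $D$
in the $x_j$, such that
\begin{equation}\label{conditions}
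\partial^mW\in(V_i)\qquad\text{for }1\le i\le n\text{ and }0\le m<(d_i-1)M.
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda$ and $D$ be as in Lemma~\ref{lem partitions}, and put
$M=\lceil(1-\e)D\rceil$. Let $\mathcal P(h)$ be the $\FF$-span of the
monomials of degree $D$ and weight at most $h$. Let $A(h)$ be the number of
these monomials, and let $A_S(h)$ be the number which contain no $x_k$ with
$k\in S$. Note that $\partial\mathcal P(h)\subset\mathcal P(h+1)$.

By Gaussian elimination there is a set $S_i\subset\{0,\dots,K\}$ of size $d_i$
such that $V_i$ has a basis of the form
\[
x_k-\sum_{j<k}a_{kj}x_j\qquad(k\in S_i),
\]
with $a_{kj}\in\FF$. Replacing a factor $x_k$ of a monomial by
$\sum_{j<k}a_{kj}x_j$ preserves the degree and lowers the weight. Repeating
this step, we see that the image of $\mathcal P(h)$ in $\FF[x]/(V_i)$ has
dimension at most $A_{S_i}(h)$.

Fix $i$ and $h$. Let $U_m$ be the set of $W\in\mathcal P(h)$ with
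$\partial^jW\in(V_i)$ for all $j<m$. The derivation $\partial$ is not
$\FF$-linear. However, for $W\in U_m$, $a\in\FF$ and $j\le m$, Leibniz's rule
gives
\[
\partial^j(aW)\equiv a\,\partial^jW\pmod{(V_i)} .
\]
Hence $U_m$ is an $\FF$-subspace, and $W\mapsto\partial^mW\bmod(V_i)$ is an
$\FF$-linear map on $U_m$ with kernel $U_{m+1}$. It follows that
$\dim U_m-\dim U_{m+1}\le A_{S_i}(h+m)$.

The solutions of \eqref{conditions} in $\mathcal P(h)$ therefore form an
$\FF$-subspace, and this subspace is non-zero if
\begin{equation}\label{enough}
A(h)>\sum_{i=1}^n\ \sum_{0\le m<(d_i-1)M}A_{S_i}(h+m).
\end{equation}
In that case we obtain $W$ by clearing denominators.

Suppose that \eqref{enough} fails for every $h\ge0$. We have
$(1-q)\sum_{h\ge0}A_S(h)q^h=Z_{D,S}$. So on multiplying by $(1-q)q^h$ and
summing over $h$ we get
\[
Z_D\le\sum_{i=1}^nZ_{D,S_i}\sum_{0\le m<(d_i-1)M}e^{\lambda m}
\le\frac1\lambda\sum_{i=1}^ne^{\lambda(d_i-1)M}Z_{D,S_i}.
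\]
Now $e^{\lambda M}\ll\lambda^{-(1-\e)}$, and Lemma~\ref{lem partitions} gives
\[
1\ll_K\sum_{i=1}^n\lambda^{-1-(1-\e)(d_i-1)+d_i}
=\sum_{i=1}^n\lambda^{\e(d_i-1)}\le n\lambda^\e .
\]
This is false when $\lambda$ is small enough.
\end{proof}

\subsection{Reflected zeros and the Proof of Theorem \ref{thm main}}

Put $y_k=(\partial+w_0)^kx_0$. Differentiating the functional equation gives
\begin{equation}\label{reflect}
y_k[s]=(-1)^k\z^{(k)}(1-s)/X(s).
\end{equation}
Also,
\begin{equation}\label{yk}
y_k=\sum_{j=0}^k\binom kj b_{k-j}x_j,\qquad b_n=(\partial+w_0)^n1\in\cR,
\end{equation}
and every $b_n$ takes the value $1$ at $w_0=1$, $w_1=w_2=\dots=0$.

Let $s^*=1-\bar s$, which has the same imaginary part as $s$. Let $S(s)$ be
the set of $k\in\{0,\dots,K\}$ with $\z^{(k)}(s)=0$. Let $V(s)$ be the
$\FF$-span of
\[
\{x_k:k\in S(s)\}\cup\{y_k:k\in S(s^*)\}.
\]
By \eqref{reflect} and complex conjugation, each of these forms vanishes when
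it is evaluated at $s$. Let $\mu(s)$ be the smaller of $K+1$ and the order of
vanishing of $\z$ at $s$. For $t>0$ we have $\mu(s^*)=\mu(s)$. By Spira's
theorem we may fix $A_0\ge1$ so that $S(s)$ and $S(s^*)$ are empty whenever
$t>0$ and $|\s|>A_0$.

\begin{lemma}\label{lem rank}
If $|\s|\le A_0$ and $t$ is sufficiently large, then
\[
\dim V(s)\ge\nu_K(s)+\nu_K(s^*)-\mu(s).
\]
\end{lemma}

\begin{proof}
For sequences as in Theorem~A with $k_r\le K$, consider the determinant of the
coefficients of $x_{j_1},\dots,x_{j_r}$ in $y_{k_1},\dots,y_{k_r}$. By
\eqref{yk} and Theorem~A it is a non-zero element of $\cR$. There are finitely
many such determinants. By Lemma~\ref{lem coeff}, none of them vanishes at $s$
when $t$ is large.

Write $\mu=\mu(s)$. Let $j_1<j_2<\cdots$ be the non-negative integers outside
$S(s)$, so that $j_1=\mu$. Let $k_1<\dots<k_r$ be the elements of $S(s^*)$
which exceed $\mu$, so that $r=\nu_K(s^*)-\mu$. If $r=0$ there is nothing to
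prove.

We claim that $j_i\le k_i$ for all $i\le r$. If not, let $i$ be least with
$j_i>k_i$. Then $i\ge2$, since $j_1=\mu<k_1$. After the terms $\z^{(j)}(s)$
with $j\in S(s)$ are dropped, the equations
\[
y_{k_1}[s]=\dots=y_{k_{i-1}}[s]=0
\]
involve only $\z^{(j_1)}(s),\dots,\z^{(j_{i-1})}(s)$. The determinant of this
system is one of those considered above. Hence $\z^{(j_1)}(s)=0$. This is
impossible, because $j_1\le K$ and $j_1\notin S(s)$.

By the claim and the first paragraph, $y_{k_1},\dots,y_{k_r}$ are linearly
independent over $\FF$ modulo the $x_k$ with $k\in S(s)$. Thus
$\dim V(s)\ge\nu_K(s)+r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
There are at most $4^{K+1}$ possibilities for the pair $(S(s),S(s^*))$. Let
$0<\e<1$, and apply Lemma~\ref{lem aux} to the corresponding spaces of
dimension at least $2$.

Each of the finitely many relations \eqref{conditions}, after multiplication
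by a non-zero $a\in\cR$, expresses $a\,\partial^mW$ as a combination of the
given generators of $V(s)$ with coefficients in $\cR[x]$. By
Lemma~\ref{lem coeff} there is a $T_0\ge1$ such that $a[s]\ne0$ for all these
$a$ when $|\s|\le A_0$ and $t>T_0$. We take $T_0$ so large that
Lemma~\ref{lem rank} also applies. At every such point $s$, the function
$W[\,\cdot\,]$ then vanishes to order at least
\[
M(\dim V(s)-1)^+\ge M\big(\nu_K(s)+\nu_K(s^*)-\mu(s)-1\big)^+ .
\]
Considering the cases $\mu(s)=0$ and $\mu(s)\ge1$ separately, we see that this
is at least
\[
M\big((\nu_K(s)-1)^++(\nu_K(s^*)-1)^+-(\mu(s)-1)^+\big).
\]

We sum over $T_0<t\le T$. The map $s\mapsto s^*$ preserves this range, and the
sum of $(\mu(s)-1)^+$ is at most $N(T)-N^d(T)$. By Lemma~\ref{lem count},
\[
2E_K(T)-\big(N(T)-N^d(T)\big)\le\Big(\frac DM+o(1)\Big)N(T)
\le\Big(\frac1{1-\e}+o(1)\Big)N(T).
\]
Since $\e$ is arbitrary, the first assertion follows. The second follows from
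\eqref{fivesixths}.
\end{proof}

\section{The Proof of Theorem \ref{thm positive}}\label{sec gauss}

Lester~\cite{L1} proved that $\z'/\z(\s+it)$ has a Gaussian limiting
distribution when $\s\to1/2$ and $(\s-1/2)L\to\infty$. In~\cite{L2} he used
this distribution to count zeros of $\z'$. To detect multiplicities we need
the corresponding limit for $\z'/\z$ as a function on a small disk. Closely
related limit theorems for sums over zeros are given in \cite{BK} under the
Riemann hypothesis and in \cite{FC} unconditionally. We include a proof of the
form we need, using Selberg's method.

Let $\cD=\{z:|z-1|\le1/2\}$. Let $\cA$ be the space of functions continuous on
$\cD$ and holomorphic inside it, with the supremum norm. Take independent
standard complex Gaussian variables $\xi_0,\xi_1,\dots$, and put
\begin{equation}\label{G}
G(z)=\frac2{(z+1)^2}\sum_{n=0}^\infty\sqrt{n+1}\;\xi_n
\Big(\frac{z-1}{z+1}\Big)^n .
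\end{equation}
This is a random element of $\cA$, and summing the series gives
$\mathbb E\,G(z)\overline{G(w)}=(z+\bar w)^{-2}$.

Let $T\to\infty$, possibly along a sequence. Let $H=H(T)$ satisfy $H\to\infty$
and $H\le\sqrt L$, and put $\delta=H/L$. Choose $t$ uniformly at random in
$(0,T)$, and set
\[
\Phi(z)=\delta\,\frac{\z'}{\z}\big(\tfrac12+it+\delta z\big).
\]

\begin{lemma}\label{lem gauss}
With probability $1-o(1)$ the function $\Phi$ has no pole on $\cD$. If $\Phi$
is replaced by $0$ in the remaining case, then it converges in distribution to
$G$ in $\cA$.
\end{lemma}

\begin{proof}
Put $x=T^{1/\sqrt H}$, so that $x=T^{o(1)}$ and $\delta\log x=\sqrt H$. Let
$\Lambda_x(n)=\Lambda(n)\min(1,\log(x^2/n)/\log x)$ for $n<x^2$. We may assume
that $t>T/L$. For $s=\frac12+it+\delta z$ with $z\in\cD$, Selberg's
unconditional formula \cite[Theorem 14.20]{T} gives
\begin{equation}\label{selberg}
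\frac{\z'}{\z}(s)=-\sum_{n<x^2}\frac{\Lambda_x(n)}{n^s}
+\frac1{\log x}\sum_\rho\frac{x^{\rho-s}-x^{2(\rho-s)}}{(s-\rho)^2}+o(1).
\end{equation}
Here $\rho=\beta+i\g$ runs over the non-trivial zeros of $\z$. Those with
$|\g|>2T$ contribute $O(xL/T)=o(1)$.

Call $\rho$ \emph{exceptional} if $\beta>\frac12+\frac\delta4$ and
$|\g|\le2T$. Selberg's density theorem \cite[Theorem 9.19(C)]{T} states that,
uniformly for $u\ge0$, there are $\ll T^{1-u/4}L$ zeros with $\beta>\frac12+u$
and $0<\g\le T$. Since $x^2\le T^{1/8}$ for large $T$, partial summation gives
\begin{equation}\label{exceptional}
\sum_{\rho\text{ exceptional}}x^{2\beta-1}\ll TLe^{-H/32}.
\end{equation}
We discard those $t$ which lie within $\delta$ of the ordinate of an
exceptional zero. By \eqref{exceptional}, they have measure
$O(THe^{-H/32})=o(T)$.

For the remaining $t$ we have $|s-\rho|^2\gg\delta^2+(t-\g)^2$ for all
$z\in\cD$ and all $\rho$. In particular $\Phi$ has no pole on $\cD$. For
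$|\g|\le2T$, the numerator in \eqref{selberg} has modulus at most
$2x^{2\beta-1}$ if $\rho$ is exceptional, and at most $2e^{-\sqrt H/4}$
otherwise. Multiply the contribution of these zeros by $\delta$, take its
maximum modulus over $\cD$, and integrate over the remaining $t$. Since
$\int_{-\infty}^\infty(\delta^2+u^2)^{-1}du=\pi/\delta$, the result is
\[
\ll\frac{TL}{\log x}\big(e^{-\sqrt H/4}+e^{-H/32}\big)=o(T).
\]
It is therefore enough to prove that
\[
Y(z)=-\delta\sum_{n<x^2}\Lambda_x(n)\,n^{-1/2-it-\delta z}
\]
converges in distribution to $G$.

Since $x=T^{o(1)}$, we may integrate any fixed moment term by term. Up to
$o(1)$, the result is the moment obtained by replacing the $p^{-it}$ with
independent variables $U_p$, uniform on the unit circle. We have
$\sum_{p\le y}(\log p)^2/p=\frac12\log^2y+O(\log y)$. Also $\delta\to0$ and
$\delta\log x\to\infty$. Hence, locally uniformly for $\Re z,\Re w>0$,
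\[
\delta^2\sum_{p<x^2}\frac{\Lambda_x(p)^2}{p^{1+\delta(z+\bar w)}}
\longrightarrow\int_0^\infty ue^{-u(z+\bar w)}\,du=\frac1{(z+\bar w)^2}.
\]
The higher prime powers contribute $o(1)$ to $Y(z)$ in mean square, and each
prime has a coefficient $O(\delta)$. Lindeberg's theorem and the inequality
$\mathbb E|\sum a_pU_p|^{2n}\le n!\,(\sum|a_p|^2)^n$ now show that the joint
moments of the sum over primes, at finitely many points, tend to those of $G$.
So the finite-dimensional distributions of $Y$ converge to those of $G$.

Finally, $\mathbb E|Y(z)|^2\ll1$ for $|z-1|\le3/4$. By Cauchy's formula and
Montel's theorem, the distributions of $Y$ are tight in $\cA$.
\end{proof}

For a holomorphic function $g$, put $B_0(g)=1$ and
$B_{j+1}(g)=B_j(g)'+gB_j(g)$. Then $B_j(h'/h)=h^{(j)}/h$, and so
\begin{equation}\label{bell}
B_j(\Phi)(z)=\delta^j\,\frac{\z^{(j)}}{\z}\big(\tfrac12+it+\delta z\big).
\end{equation}

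\begin{proof}[Proof of Theorem \ref{thm positive}]
Let $h(z)=1+(z-1)^{k+1}$ and $g_0=h'/h\in\cA$. Then
$B_k(g_0)=(k+1)!\,(z-1)/h(z)$. By Cauchy's estimates and Rouch\'e's theorem,
there is an open ball $\mathcal U\subset\cA$ about $g_0$ such that, for every
$g\in\mathcal U$, the function $B_k(g)$ has exactly one zero in $|z-1|<1/4$,
counted with multiplicity.

The probability $p_k$ that $G\in\mathcal U$ is positive. Indeed,
$v=(z-1)/(z+1)$ maps $\cD$ onto a closed disk inside $|v|\le1/3$. So $g_0$ is
a uniform limit of functions $2(z+1)^{-2}Q(v)$ with $Q$ a polynomial. With
positive probability, any fixed number of initial coefficients in \eqref{G}
are as close as we wish to those of $Q$. The rest of the series is independent
of them, and its expected norm tends to zero as that number grows.

Suppose that the theorem is false. Then $N_k^*(T+1)=o(TL)$ along some sequence
of $T$. Choose $H\to\infty$ so slowly that $HN_k^*(T+1)=o(TL)$ along this
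sequence. By Lemma~\ref{lem gauss} and \eqref{bell}, there is a set of
$t\in(1,T)$, of measure at least $(p_k-o(1))T$, for which $\z^{(k)}$ has a
simple zero with ordinate within $\delta/4$ of $t$. Hence
\[
(p_k-o(1))T\le\frac{H}{2L}N_k^*(T+1)=o(T),
\]
which is a contradiction.
\end{proof}

\section{The Proofs of Theorems \ref{thm explicit} and \ref{thm limit}}
\label{sec last}

Let $N_k^{>m}(T)$ count, with multiplicity, the zeros of $\z^{(k)}$ with
$0<t\le T$ whose multiplicity exceeds $m$. Theorem~\ref{thm main} sees only a
fixed number of derivatives, so we first bound this quantity.

\begin{lemma}\label{lem high}
For every $k\ge1$ we have
\[
\lim_{m\to\infty}\ \limsup_{T\to\infty}\frac{N_k^{>m}(T)}{N(T)}=0 .
\]
\end{lemma}

\begin{proof}
It is enough to show that $N_k^{>m}(T)=o(TL)$ along any sequence on which both
$T$ and $m$ tend to infinity. We use the notation of Section~\ref{sec gauss}
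with $H=\min(m^{1/3},\sqrt L)$. Put $f=\z^{(k)}$ and
$\s_\pm=\frac12\pm\delta$.

We begin by estimating $f'/f$ on the lines $\s=\s_\pm$. By \eqref{G}, the
vector $(G(1),\dots,G^{(k-1)}(1))$ is an invertible linear image of
$(\xi_0,\dots,\xi_{k-1})$. Since $B_k(G)(1)$ is a non-zero polynomial in this
vector, it is almost surely non-zero. By Lemma~\ref{lem gauss} and
\eqref{bell}, the variable
\[
\delta\frac{f'}f(\s_++it)=\frac{B_{k+1}(\Phi)(1)}{B_k(\Phi)(1)}
\]
converges in distribution. So $(f'/f)(\s_++it)=o(L)$ in probability.

Next, the functional equation gives $(\z'/\z)(s)=-\omega(s)-(\z'/\z)(1-s)$. At
$s=\s_-+it$, the $j$th derivative of the last term has modulus
$\delta^{-j-1}|\Phi^{(j)}(1)|$, which is $o(L^{j+1})$ in probability. For
$t>T/L$ we also have $\omega(s)\sim L$, and $\omega^{(j)}(s)\ll1$ for $j\ge1$.
Hence $(\z^{(j)}/\z)(s)=B_j(\z'/\z)(s)=(1+o(1))(-L)^j$ in probability, for
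each fixed $j$. We conclude that there is a set $\mathcal G\subset(T/L,T)$ of
measure $(1-o(1))T$ on which, uniformly,
\begin{equation}\label{two lines}
\frac{f'}f(\s_++it)=o(L),\qquad\frac{f'}f(\s_-+it)=-L+o(L).
\end{equation}

We now use a partial fraction formula, as in \cite{LM}. The function
$(s-1)^{k+1}f(s)$ is entire of order one. By Spira's results, its real zeros
are $-2n+O(1)$, $n\ge1$, and its non-real zeros $\varrho=\beta+i\g$ have
bounded real parts. In particular $\sum_\varrho|\Re(1/\varrho)|$ converges.
Hadamard's factorization therefore gives, for $0\le\s\le1$ and $t\ge2$,
\begin{equation}\label{hadamard}
\Re\frac{f'}f(s)=-\frac12\log t+\sum_\varrho\frac{\s-\beta}{|s-\varrho|^2}
+O(1).
\end{equation}
Put $P_\varrho^\pm(t)=|\s_\pm-\beta|/|\s_\pm+it-\varrho|^2$. Combining
\eqref{two lines} with \eqref{hadamard} and dropping terms of one sign, we
find that for $t\in\mathcal G$
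\begin{equation}\label{poisson}
\sum_{\beta>\s_-}P_\varrho^-(t)\ge\big(\tfrac12-o(1)\big)L,\qquad
\sum_{\beta<\s_+}P_\varrho^+(t)\ge\big(\tfrac12-o(1)\big)L .
\end{equation}
Each term here has integral $\pi$ over the real line. By \eqref{berndt}, the
zeros with $\g\notin(0,T]$ contribute $O(L^2)$ in total to the integrals over
$(0,T)$.

Integrating the first inequality in \eqref{poisson} over $\mathcal G$, we see
that at least $(1-o(1))TL/2\pi$ zeros have $\beta>\s_-$ and $0<\g\le T$. By
\eqref{berndt}, only $o(TL)$ zeros in this range of $\g$ have $\beta\le\s_-$.

Let $\mathcal Z$ be the multiset of zeros with $\beta>\s_-$, $0<\g\le T$ and
multiplicity greater than $m$. It has $O(TL/m)$ distinct elements. Remove from
$\mathcal G$ all $t$ within $H\delta$ of their ordinates. The measure removed
is $O(TH^2/m)=o(T)$. Now integrate the second inequality in \eqref{poisson}
over the remaining set. A zero in $\mathcal Z$ occurs in this sum only if
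$0<\s_+-\beta<2\delta$, and it then contributes at most
\[
\int_{|u|>H\delta}\frac{2\delta}{u^2}\,du=\frac4H .
\]
Therefore
\[
\big(\tfrac12-o(1)\big)TL\le\pi\big(N_k(T)-|\mathcal Z|\big)
+\frac4HN_k(T)+O(L^2).
\]
By \eqref{berndt} this gives $|\mathcal Z|=o(TL)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm explicit}]
Fix $m$, and take $K=k+m+2$. A zero $s$ of $\z^{(k)}$ of multiplicity
$j\le m$ has $\nu_K(s)\ge j$. Hence
\begin{equation}\label{first}
N_k(T)-N_k^d(T)\le E_K(T)+N_k^{>m}(T).
\end{equation}

Next consider the orders of vanishing of $\z^{(k)}$, $\z^{(k+1)}$ and
$\z^{(k+2)}$ at a point $s$. Suppose that all three are at most $m$ and that
one of them is at least $2$. If $j$ is the first order which is at least $2$,
then those which follow it, if any, are $j-1$ and $j-2$. So the orders which
are at least $2$ have sum at most $3(j-1)\le3(\nu_K(s)-1)$. If instead one of
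the three orders exceeds $m$, we bound their sum by three times the largest.
This gives
\begin{equation}\label{second}
\sum_{i=k}^{k+2}\big(N_i(T)-N_i^*(T)\big)
\le3E_K(T)+3\sum_{i=k}^{k+2}N_i^{>m}(T).
\end{equation}

Insert Theorem~\ref{thm main} into \eqref{first} and \eqref{second}, and
divide by $N(T)$. Let $T\to\infty$ and then $m\to\infty$. The theorem follows
from \eqref{berndt}, \eqref{fivesixths} and Lemma~\ref{lem high}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm limit}]
For integers $0\le a<b$, let $R(a,b;T)$ be the number of points $s$ with
$0<t\le T$ for which $\{a,\dots,b\}$ is a maximal set of consecutive integers
$j\ge0$ with $\z^{(j)}(s)=0$. This number is at most $N_a(T)$. By a diagonal
argument we may pass to a subsequence along which all the limits
\[
r(a,b)=\lim\frac{R(a,b;T)}{N(T)}
\]
exist. The maximal sets belonging to one point are disjoint, so
$\sum_{a<b\le K}(b-a)R(a,b;T)\le E_K(T)$. The constant in
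Theorem~\ref{thm main} does not depend on $K$, and hence
\begin{equation}\label{summable}
\sum_{0\le a<b<\infty}(b-a)\,r(a,b)\le\frac7{12}.
\end{equation}

If $a\le k<b$, then a point counted by $R(a,b;T)$ is a zero of $\z^{(k)}$ of
multiplicity $b-k+1$. Every multiple zero arises in this way exactly once.
Thus, for $m\ge2$,
\[
N_k(T)-N_k^*(T)=\sum_{a\le k<b<k+m}(b-k+1)R(a,b;T)+N_k^{>m}(T).
\]
By Lemma~\ref{lem high}, the limit $\kappa_k$ exists and
\[
1-\kappa_k=\sum_{a\le k<b}(b-k+1)\,r(a,b)
\le2\sum_{b>k}\ \sum_{a<b}(b-a)\,r(a,b).
\]
The last double sum is a tail of the convergent series \eqref{summable}. Hence
$\kappa_k\to1$.

Finally, suppose that the last assertion of the theorem fails for some $\e>0$.
Then for every $n$ there is a $T_n>n$ with $N_k^*(T_n)\le(1-\e)N_k(T_n)$ for
all $1\le k\le n$. Along the subsequence of $(T_n)$ constructed above we have
$\kappa_k\le1-\e$ for every $k$, which contradicts $\kappa_k\to1$.
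\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} L. Alp\"oge and R. Furman, \emph{More than two thirds of the zeta
zeros are simple and on the critical line}, arXiv:2608.13637.

\bibitem{Be} B. C. Berndt, \emph{The number of zeros for $\zeta^{(k)}(s)$},
J. London Math. Soc. (2) \textbf{2} (1970), 577--580.

\bibitem{BPS} T. Binder, S. Pauli and F. Saidak, \emph{New zero-free regions
for the derivatives of the Riemann zeta function}, arXiv:1002.0362.

\bibitem{BK} P. Bourgade and J. Kuan, \emph{Strong Szeg\H o asymptotics and
zeros of the zeta-function}, Comm. Pure Appl. Math. \textbf{67} (2014),
1028--1044.

\bibitem{Co} J. B. Conrey, \emph{Zeros of derivatives of Riemann's
$\xi$-function on the critical line}, J. Number Theory \textbf{16} (1983),
49--74; II, \textbf{17} (1983), 71--75.

\bibitem{De} J.-P. Demailly, \emph{Holomorphic Morse inequalities and the
Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. \textbf{7} (2011),
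1165--1207.

\bibitem{EL} P. Erd\H os and J. Lehner, \emph{The distribution of the number
of summands in the partitions of a positive integer}, Duke Math. J. \textbf{8}
(1941), 335--345.

\bibitem{FC} \emph{Field convergence and multilinear statistics of the zeros
of the Riemann zeta-function}, preprint, arXiv:2612.25550.

\bibitem{GV} I. Gessel and G. Viennot, \emph{Binomial determinants, paths, and
hook length formulae}, Adv. Math. \textbf{58} (1985), 300--321.

\bibitem{GG} M. Green and P. Griffiths, \emph{Two applications of algebraic
geometry to entire holomorphic mappings}, The Chern Symposium 1979, Springer,
1980, 41--74.

\bibitem{HB} D. R. Heath-Brown, \emph{Simple zeros of the Riemann
zeta-function on the critical line}, Bull. London Math. Soc. \textbf{11}
(1979), 17--18.

\bibitem{Ho} O. H\"older, \emph{Ueber die Eigenschaft der Gammafunction keiner
algebraischen Differentialgleichung zu gen\"ugen}, Math. Ann. \textbf{28}
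(1887), 1--13.

\bibitem{La} Y. Lamzouri, \emph{A new proof that more than $2/3$ of the zeros
of the Riemann zeta function are simple and on the critical line},
arXiv:2609.02882.

\bibitem{L1} S. J. Lester, \emph{The distribution of the logarithmic
derivative of the Riemann zeta-function}, Q. J. Math. \textbf{65} (2014),
1319--1344.

\bibitem{L2} S. J. Lester, \emph{On the distribution of the zeros of the
derivative of the Riemann zeta-function}, Math. Proc. Cambridge Philos. Soc.
\textbf{157} (2014), 425--442.

\bibitem{LM} N. Levinson and H. L. Montgomery, \emph{Zeros of the derivatives
of the Riemann zeta-function}, Acta Math. \textbf{133} (1974), 49--65.

\bibitem{Os} A. Ostrowski, \emph{\"Uber Dirichletsche Reihen und algebraische
Differentialgleichungen}, Math. Z. \textbf{8} (1920), 241--298.

\bibitem{Si} J. H. Silverman, \emph{Generalized greatest common divisors,
divisibility sequences, and Vojta's conjecture for blowups}, Monatsh. Math.
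\textbf{145} (2005), 333--350.

\bibitem{Sp} A. Speiser, \emph{Geometrisches zur Riemannschen Zetafunktion},
Math. Ann. \textbf{110} (1935), 514--521.

\bibitem{S1} R. Spira, \emph{Zero-free regions of $\zeta^{(k)}(s)$}, J. London
Math. Soc. \textbf{40} (1965), 677--682.

\bibitem{S2} R. Spira, \emph{Another zero-free region for $\zeta^{(k)}(s)$},
Proc. Amer. Math. Soc. \textbf{26} (1970), 246--247.

\bibitem{T} E. C. Titchmarsh, \emph{The Theory of the Riemann Zeta-function},
2nd ed., revised by D. R. Heath-Brown, Oxford University Press, 1986.

\end{thebibliography}

\end{document}
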